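\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Quasi-isometric rigidity of generic convex domains in $\mathbb{C}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq3$, every Kobayashi quasi-isometry from a convex polytope in general position to a bounded convex domain in $\CC^n$ is at bounded distance from a complex affine or conjugate affine bijection. As an application, a Baire generic bounded convex domain is determined, up to such maps, by the quasi-isometry class of its Kobayashi distance. The main tool is a boundary extension theorem for quasi-isometries at corners, which requires no regularity of the target. It also shows that a bounded convex domain quasi-isometric to the polydisc is a linear product of planar domains.
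\end{abstract}
\maketitle

\section{Introduction}

A quasi-isometry for the Kobayashi distance need not be holomorphic, or even continuous, but it often has boundary values. Balogh and Bonk \cite{BB} showed this for strongly pseudoconvex domains by means of Gromov hyperbolicity. The same approach covers smooth convex domains of finite type \cite{Z16}, Gromov hyperbolic convex domains \cite{BGZ} and pseudoconvex domains of finite type in $\CC^2$ \cite{Fi}. In the last case Liu, Pu and Wang \cite{LPW} proved that the boundary map is bi-H\"older. Sarkar \cite{Sa} has recently obtained bi-H\"older extensions of bi-Lipschitz maps for several classes of domains which need not be Gromov hyperbolic.

For biholomorphisms, a boundary extension theorem is a step towards classification. So it is natural to ask how much of a domain is determined by its quasi-isometry class. The standard examples suggest that very little is. By Gray's stability theorem and the distance formula in \cite{BB}, every smoothly bounded strongly convex domain is quasi-isometric to the ball. For the Hilbert metric, the real analogue of the Kobayashi metric, all polytopes of a given dimension are bi-Lipschitz equivalent \cite{Be,Ve}. The classical rigidity theorems for quasi-isometries \cite{Pa,KL} concern symmetric spaces. Those for convex domains, due to Suffridge \cite{Su} and to Mok and Tsai \cite{MT}, concern holomorphic maps.

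We show that, for convex domains of dimension at least three, rigidity is nevertheless the rule. An \emph{affine equivalence} is a complex affine bijection of $\CC^n$, or such a map followed by complex conjugation. Write a bounded open polytope as
\[
P=\{z\in\CC^n:\re \ell_j(z)>0,\ 1\leq j\leq m\},
\]
with one complex affine function $\ell_j$ for each facet. We say that $P$ is \emph{in general position} if
\begin{enumerate}
\item[(G1)] $P$ is simple, that is, each vertex lies in exactly $2n$ facets;
\item[(G2)] any $n$ of the $d\ell_j$ are linearly independent, and the coefficients of the relation $\sum a_j\,d\ell_j=0$ among any $n+1$ of them satisfy $a_j/a_l\notin\RR$ for $j\ne l$;
\item[(G3)] there are no complex linear coordinates in which every $d\ell_j$ is a complex multiple of a functional with real coefficients.
\end{enumerate}
These conditions can be achieved by an arbitrarily small perturbation of the $\ell_j$. Our main result is the following.

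\begin{thm}\label{poly}
Let $n\geq3$, let $P\subset\CC^n$ be a polytope in general position, and let $\Omega\subset\CC^n$ be any bounded convex domain. If $f:P\to\Omega$ is a quasi-isometry for the Kobayashi distances, then there is an affine equivalence $A$ with
\[
A(P)=\Omega\quad\text{and}\quad \sup_{x\in P}d_\Omega(f(x),A(x))<\infty .
\]
\end{thm}

The bounded convex domains in $\CC^n$ form a Baire space under the Hausdorff distance. As an application we obtain:

\begin{thm}\label{generic}
Let $n\geq 3$. For every $D$ in a residual set of bounded convex domains in $\CC^n$, each bounded convex domain in $\CC^n$ which is quasi-isometric to $D$ is affinely equivalent to $D$.
\end{thm}

By a theorem of Klee \cite{Kl}, a generic $D$ is strictly convex with $C^1$ boundary. Thus rigidity occurs without any corner or analytic disc in the boundary.

Both theorems rest on an extension theorem for a situation in which Gromov hyperbolicity fails. Let $\HH=\{\re\zeta>0\}$.

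\begin{thm}\label{corner}
Let $n\geq2$, let $I\subset\RR^n$ be open and convex, and let $P\subset\HH^n$ be a convex domain which coincides with $\HH^n$ near each point of $iI$. Let $f$ be a quasi-isometry from $P$ to a bounded convex domain $\Omega\subset\CC^n$. Then there are independent complex linear functionals $L_1,\dots,L_n$, continuous locally injective curves $\gamma_j$ in $\partial L_j(\Omega)$, and a map $\Phi:iI\to\partial\Omega$ such that
\[
L_j(\Phi(iy))=\gamma_j(y_j)\qquad(y\in I,\ 1\leq j\leq n),
\]
and $\lim_{x\to q}f(x)=\Phi(q)$ for all $q$ in a dense open subset of $iI$.
\end{thm}

\begin{cor}\label{polydisc}
A bounded convex domain in $\CC^n$ is quasi-isometric to the polydisc of $\CC^n$ if and only if it is a product of planar domains in some complex linear coordinates.
\end{cor}

\begin{rmk}
For biholomorphisms, Corollary \ref{polydisc} follows from \cite{Su}. Condition (G3) cannot be omitted from Theorem \ref{poly}. If it fails, then by \eqref{graham} below the map $x+iy\mapsto x+2iy$, in the coordinates concerned, is bi-Lipschitz from $P$ onto another polytope. Theorems \ref{poly} and \ref{generic} have no analogue for $n=1$, and we do not decide them for $n=2$.
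\end{rmk}

The difficulty is that nothing is assumed about $\partial\Omega$. As in Frankel's work \cite{Fr89}, we rescale $\Omega$ to obtain limits which are invariant under translations. The product theorem of Kleiner and Leeb, together with Stokes' formula, forces certain of these limits to split. Convexity then turns the splitting of the limits into an exact splitting of a piece of $\partial\Omega$. Finally, on the $(n-1)$-dimensional faces of a polytope the curves $\gamma_j$ satisfy an abelian relation, in the sense of classical web geometry, and this forces them to be affine.

Section 2 collects the known results that we use. Section 3 treats the limit domains, and Section 4 contains the estimates near a corner. Theorem \ref{corner} and its corollary are proved in Section 5, and the two rigidity theorems in Section 6.

\section{Preliminaries}

\subsection{Notation}
(1) For $z\in\CC^n$ let $|z|=\max|z_j|$. The standard basis is $e_1,\dots,e_n$, and $\one=\sum e_j$. We put $\RR_+=(0,\infty)$ and $U=\{\zeta\in\HH:|\zeta|<1\}$.

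(2) The Kobayashi metric $K_D$ and distance $d_D$ are normalized by $K_\HH(\zeta;v)=|v|/\re\zeta$.

(3) A map $f$ is a \emph{$\lambda$-quasi-isometric embedding} if
\[
\lambda^{-1}d(x,x')-\lambda\leq d(f(x),f(x'))\leq\lambda d(x,x')+\lambda .
\]
It is a \emph{$\lambda$-quasi-isometry} if, in addition, its image is $\lambda$-dense.

(4) A constant is \emph{uniform} if it depends only on $n$ and on the constant $\lambda$ of the given quasi-isometry. A uniform quasi-isometry or quasi-geodesic is one with uniform constants. We write $a\approx b$ if the Kobayashi distance from $a$ to $b$ is at most a uniform constant. The symbols $\lesssim$ and $\asymp$ have their usual meaning.

\subsection{The Kobayashi metric on convex domains}
Let $\mathcal C_n$ be the set of convex domains in $\CC^n$ which contain no complex line. They are proper geodesic spaces for the Kobayashi distance. A complex affine function $\nu$ \emph{supports} $D\in\mathcal C_n$ at $\xi\in\partial D$ if $\re\nu>0$ on $D$ and $\nu(\xi)=0$. Its \emph{direction} is $[d\nu]\in\CC\mathbb P^{n-1}$. By \cite{Gr},
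\begin{equation}\label{graham}
\frac1r\leq K_D(z;v)\leq\frac2r,\qquad \frac1r=\sup_\nu\frac{|d\nu(v)|}{\re\nu(z)},
\end{equation}
where $\nu$ runs over the supporting functions. Equivalently, $r$ is the largest number such that $z+\zeta v\in D$ for $|\zeta|<r$. It follows that
\begin{equation}\label{disp}
d_D(z,z+v)\geq\log\big(1+\tfrac12K_D(z;v)\big),\qquad d_D(z,z+v)\leq2\ \text{ if }K_D(z;v)\leq\tfrac12 .
\end{equation}
Convergence of domains means local Hausdorff convergence.

\begin{lemma}[\cite{Fr91,Z16}]\label{frankel}
Let $z_k\in D_k\in\mathcal C_n$. There are complex affine bijections $A_k$ such that, along a subsequence, $A_kD_k\to D_\infty\in\mathcal C_n$ and $A_kz_k\to z_\infty\in D_\infty$. Along a convergent sequence in $\mathcal C_n$, the Kobayashi metrics and distances converge locally uniformly.
\end{lemma}

\subsection{Quasi-isometries}
We use the following facts about the hyperbolic plane \cite{BH,CDP}. Quasi-geodesics stay uniformly close to geodesics (the Morse lemma). A path which is a $\lambda$-quasi-geodesic on all intervals of a sufficiently large length $R(\lambda)$ is a uniform quasi-geodesic (the local-to-global principle). A quasi-isometric embedding of $\HH$ or of $(U,d_\HH)$ into $\HH$ has continuous, injective and uniformly quasi-M\"obius boundary values. Two such embeddings with the same boundary values on an arc are uniformly close on the convex hull of that arc.

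\begin{thm}[{Kleiner--Leeb \cite[Theorem 1.1.2]{KL}}]\label{KL}
Up to a permutation of the factors, a quasi-isometry of $\HH^n$ is at uniformly bounded distance from a product of uniform quasi-isometries of $\HH$.
\end{thm}

\begin{thm}[Hinkkanen, Markovic; see \cite{Ma}]\label{HM}
A group of $K$-quasisymmetric homeomorphisms of the circle is conjugate to a M\"obius group by a $K_1$-quasisymmetric map, where $K_1$ depends only on $K$.
\end{thm}

\subsection{Blow-ups at a corner}\label{setting}
Until the end of Section 4, $P\subset\HH^n$ is a convex domain which coincides with $\HH^n$ near $0$, $\Omega\subset\CC^n$ is a bounded convex domain, and $g=(g_1,\dots,g_n):\Omega\to P$ is a quasi-isometry. Since $P$ contains a product of half-discs, we have $d_{\HH^n}\leq d_P\leq d_{\HH^n}+1$ near $0$.

A sequence $z_k\in\Omega$ is \emph{deep} if $g(z_k)\to0$. For such a sequence, choose $A_k$ as in Lemma \ref{frankel}, and let $B_k$ be the product of affine automorphisms of $\HH$ which sends $g(z_k)$ to $\one$. Then $B_kP\to\HH^n$. Along a subsequence, $B_kgA_k^{-1}$ converges on a countable dense set. Hence it converges locally uniformly, up to a uniform additive error, to a uniform quasi-isometry $g^\infty:\Omega_\infty\to\HH^n$. We call $(\Omega_\infty,g^\infty)$ a \emph{blow-up}. By a diagonal argument, a limit of rescalings of a blow-up is again a blow-up, up to bounded error.

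\begin{defn}
A sequence of complex affine images $\Omega_k=A_k\Omega$ is \emph{standard} if $\Omega_k\to\HH^n$, the sequence $A_k^{-1}\one$ is deep, and its blow-ups have the form $g^\infty\approx\varphi_1\times\dots\times\varphi_n$ with $\varphi_j(\infty)=\infty$. We then write $g$ also for $g\circ A_k^{-1}$, and put
\[
s_j=\re g_j(\one),\qquad m_k=\min_j\log(1/s_j).
\]
The number $m_k$ is the \emph{depth}. It tends to infinity.
\end{defn}

\section{Convex domains invariant under translations}

In the next three lemmas, $D\in\mathcal C_n$ and $G:D\to\HH^n$ is a quasi-isometry. To \emph{normalize} $G$ is to compose each $G_j$ with a uniform quasi-isometry of $\HH$.

\begin{lemma}\label{action}
Suppose that $D$ is invariant under translation by a real subspace $W$. After normalizing $G$, there are continuous homomorphisms $\sigma_j:W\to\Aut(\HH)$ with $G_j(z+v)\approx\sigma_j(v)G_j(z)$.
\end{lemma}

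\begin{proof}
Conjugation by $G$ turns the translations into uniform quasi-isometries of $\HH^n$. By Theorem \ref{KL}, $W$ acts on the union of the $n$ boundary circles by uniformly quasi-M\"obius maps. Since $W$ is divisible, it preserves each circle and its orientation. The action is continuous, because a small translation moves the points of a large ball by at most $1$. Now apply Theorem \ref{HM} and extend the conjugating maps to $\HH$.
\end{proof}

If $D+\HH e_1\subset D$, then
\[
D=\{z=(w,z'):\ z'\in Q,\ \delta(z):=\re w-h(z')>0\}
\]
for a convex function $h$ on a convex domain $Q\subset\CC^{n-1}$.

\begin{lemma}\label{split}
Suppose that $D+\HH e_1\subset D$.

\textup{(a)} After normalizing $G$, there is a nonempty set $S$ of indices such that, for $s\in\RR$,
\[
G_j(z+ise_1)\approx G_j(z)+is\ \ (j\in S),\qquad G_l(z+ise_1)\approx G_l(z)\ \ (l\notin S).
\]
Moreover $\delta\asymp\min_{j\in S}\re G_j$.

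\textup{(b)} If $S=\{j\}$, then $h$ is affine, so that $D$ is complex affinely equivalent to $\HH\times Q$. Moreover $G_l(w,z')\approx G_l(\tilde w,z')$ for $l\neq j$ and all $w,\tilde w$, and $Q$ is quasi-isometric to $\HH^{n-1}$.
\end{lemma}

\begin{proof}
(a) The function $\log\delta$ is $1$-Lipschitz and unbounded above, and $K_D(z;e_1)\asymp1/\delta(z)$. So translation by $ise_1$ moves the points of arbitrarily large balls by at most $1$. Hence each $\sigma_j(ise_1)$ has uniformly bounded displacement on arbitrarily large balls of $\HH$. This excludes hyperbolic and elliptic one-parameter groups. Thus each $\sigma_j$ is trivial or parabolic, and in the second case an isometry of $\HH$ conjugates it to $\zeta\mapsto\zeta+is$. The orbits are unbounded, so $S\ne\emptyset$. Comparing displacements in $D$ and in $\HH^n$ by means of \eqref{disp} gives the last assertion.

(b) Let $c$ be a smooth closed curve in $Q$ such that $h$ is differentiable at almost every point of $c$. For small $\delta_0>0$, lift $c$ to a curve $(w,c)$ in $\{\delta=\delta_0\}$ by solving $w'=2\partial h(c')$. Let $z$ be a point of the lift and $v$ its velocity. Then
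\[
\delta(z+\zeta v)\geq\delta_0-C|\zeta|,\qquad\text{and}\qquad \delta(z+\zeta v)=\delta_0-o(|\zeta|)\ \text{ almost everywhere},
\]
with error terms independent of $\delta_0$. By \eqref{graham} and dominated convergence, the lift has Kobayashi length $o(1/\delta_0)$. Since $\re G_j\asymp\delta_0$ along it, the values of $G_j$ at its endpoints differ by $o(1)$ as $\delta_0\to0$.

On the other hand, the endpoints differ by $ise_1$, where $s=\im\int_c2\partial h$ does not depend on $\delta_0$. By (a), the two values of $G_j$ differ by $is+O(\delta_0)$. Hence $s=0$. This applies to almost every small translate of any closed curve, so the mollifications of $h$ are pluriharmonic by Stokes' formula. They are also convex, hence affine, and so is $h$.

Now $\Aut(\HH)$ acts on $D=\HH\times Q$, and hence on the boundary circles of $\HH^n$. This group is simple, so it preserves each circle. Its translations act trivially on the circles $l\neq j$, so the whole group does. This gives $G_l(w,z')\approx G_l(\tilde w,z')$. Consequently the maps $G_j(\cdot,z')$ are uniform quasi-isometric embeddings of $\HH$. They are at finite distance from each other, and so they are uniformly close. Thus $G$ is close to a product map, and its second factor is a quasi-isometry $Q\to\HH^{n-1}$.
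\end{proof}

\begin{lemma}\label{tube}
Suppose that $D=B+i\RR^n$ with $B\subset\RR^n$, and that $d_D(z,z+isv)=o(s)$ as $s\to\infty$ for every $v\in\RR^n$. Then $B$ is a real affine image of $\RR_+^n$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{action} with $W=i\RR^n$. Each $\sigma_j$ has connected abelian image, so $\sigma_j(iv)=\exp(\mu_j(v)X_j)$ with $\mu_j$ real linear. By hypothesis none of these groups is hyperbolic. Every nonzero $v$ has unbounded orbits, so the $\mu_j$ of the parabolic groups have no common nonzero root. Hence all $n$ groups are parabolic, and we may take the $\mu_j$ as coordinates. Then $G_j(z+iv)\approx G_j(z)+iv_j$, and \eqref{disp} gives
\[
K_D(z;v)\asymp\max_j\frac{|v_j|}{\re G_j(z)}\qquad(v\in\RR^n).
\]
Let $b$ be a smooth point of $\partial B$ with inner normal $e$. If $v$ is tangent at $b$, then $K_D(b+te;v)=o(1/t)$ as $t\to0$. If some such $v$ had no zero coordinate, we would get $K_D(b+te;e)=o(1/t)$, which is false. So every tangent hyperplane of $B$ is parallel to a coordinate hyperplane, and $B$ is a product of intervals. A bounded interval would contradict the hypothesis, and none of the intervals is $\RR$.
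\end{proof}

\begin{lemma}\label{exist}
In the setting of Section \ref{setting} there is a standard sequence.
\end{lemma}

\begin{proof}
We first show, by induction on $n$, that if $D\in\mathcal C_n$ is quasi-isometric to $\HH^n$, then $\HH^n$ is a limit of complex affine images of $D$. Rescale along the inner normal at a smooth boundary point. The complex normal slices converge to a half-plane, so we may assume that $D+\HH e_1\subset D$. This settles $n=1$. In general, choose $j\in S$ and rescale at points $z_k$ with $G_j(z_k)\approx1/k$ and $G_l(z_k)\approx1$ for $l\neq j$. Here $\delta(z_k)\asymp 1/k$, so the limit satisfies Lemma \ref{split} with $S=\{j\}$. It is therefore $\HH\times Q$, and we apply the induction hypothesis to $Q$.

It follows that some blow-up has $\Omega_\infty=\HH^n$. By Theorem \ref{KL}, after permuting its coordinates we have $g^\infty\approx\prod\varphi_j$. Choose $y\in\RR^n$ with $\varphi_j(iy_j)\neq\infty$ for all $j$, and rescale once more at $iy+t\one$, $t\to0$. The new factors fix $\infty$.
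\end{proof}

\section{Estimates near a corner}

We show that the domains of a standard sequence are eventually exact products near a piece of their boundary. The first lemma says that, away from the corner, their complex tangent spaces are constant to very high accuracy.

\begin{lemma}\label{flat}
Let $(\Omega_k)$ be standard. Fix $j$ and $R,N\geq1$, and let $Z_k$ be the set of $\xi\in\partial\Omega_k$ with $|\xi|\leq R$ and $\re\xi_l\geq1/R$ for $l\neq j$. For all large $k$:

\textup{(a)} the directions of all functions supporting $\Omega_k$ at points of $Z_k$ are within $e^{-Nm_k}$ of each other;

\textup{(b)} $\re g_j(\xi+\delta e_j)\leq Cs_j\delta^c$ for $\xi\in Z_k$ and $e^{-Nm_k}\leq\delta\leq1$. Here $c>0$ is uniform, and $C$ depends also on $R$.
\end{lemma}

\begin{proof}
For $\xi\in Z_k$, the ray $z(t)=\xi+e^{-t}e_j$, $t\geq0$, is a uniform quasi-geodesic by \eqref{graham}. Fix a large uniform constant $C_1$, and then a number $T$ which is large in terms of $C_1$ and $N$. Call $t$ \emph{slow} if
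\[
d_\HH\big(g_l(z(t)),g_l(z(t+\tau))\big)\leq C_1\qquad(0\leq\tau\leq T,\ l\neq j).
\]
In Steps 1 and 2, let $\xi_k\in Z_k$ and $t_k\leq5Nm_k$, and assume that all multiples of $T$ in $[0,t_k)$ are slow. Then on $[0,t_k]$
\begin{equation}\label{drift}
d_\HH\big(g_l(z(t)),g_l(z(t'))\big)\leq C_1\big(|t-t'|/T+3\big)\qquad(l\neq j).
\end{equation}

\emph{Step 1. The sequence $z(t_k)$ is deep.} The right side of \eqref{drift} is at most $m_k/2$. So for $l\ne j$ the Euclidean change of $g_l(z(t))$ is $O(s_le^{m_k/2})=o(1)$. As long as $g(z(t))$ stays near $0$, it is a quasi-geodesic of $\HH^n$. By \eqref{drift} and the choice of $T$, the component $g_j(z(t))$ is then a uniform quasi-geodesic of $\HH$. After normalization by $B_k$, it follows a ray $\varphi_j(iy+e^{-t})$, $|y|\leq R$, for a time tending to infinity. The endpoint of this ray is bounded, since $\varphi_j(\infty)=\infty$. The Morse lemma gives
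\begin{equation}\label{down}
\re g_j(z(t))\leq Cs_je^{-ct},\qquad |g_j(z(t))-g_j(\one)|\leq Cs_j .
\end{equation}
Hence $g(z(t))$ does not leave a small neighborhood of $0$ on $[0,t_k]$, and $g(z(t_k))\to0$.

\emph{Step 2. Every blow-up at $z(t_k)$ is a product $\HH\times Q$, where $\HH$ is in the direction of $e_j$, and each $g_l^\infty$, $l\ne j$, is constant along $\HH$ up to a uniform error.} If $t_k$ is bounded, this holds because the sequence is standard. Let $t_k\to\infty$. For $\zeta\in\HH$ we have $\xi_k+\zeta e_j\in\Omega_k$ for large $k$, and so $\xi_k+e^{-t_k}\zeta e_j\in\Omega_k$. Thus Lemma \ref{split} applies to the blow-up. At the limit of the points $z(t_k-\tau)$ we have $\delta=e^\tau$. So for $l\in S$, part (a) of that lemma shows that $g^\infty_l$ moves along this ray by at least $c'\tau-O(1)$, with $c'>0$ uniform. Since $T>C_1/c'$, \eqref{drift} forces $S=\{j\}$, and part (b) applies.

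By the choice of $C_1$, Step 2 shows that $t_k$ is slow for large $k$. Taking for $t_k$ the first multiple of $T$ which is not slow, we conclude that for large $k$ there is no such multiple in $[0,5Nm_k]$, for any $\xi\in Z_k$. Hence \eqref{down} proves (b), and Step 2 holds for all $t_k\leq 5Nm_k$.

\emph{Step 3.} Let $\nu$ support $\Omega_k$ at $\xi$. We claim that, for large $k$,
\[
K_{\Omega_k}(z(t+1);v)\leq e^{1/4}K_{\Omega_k}(z(t);v)\qquad(v\in\ker d\nu,\ t\leq5Nm_k).
\]
Otherwise, blow up along a sequence of counterexamples. The points $\xi$ converge to a point of $\partial\HH\times Q$, so $\ker d\nu$ converges to $\{0\}\times\CC^{n-1}$. On such vectors the limit metric is $K_Q$, which does not change along $\HH$. This is a contradiction. Thus $K_{\Omega_k}(z(t);v)\lesssim e^{t/4}|v|$. With $\delta=e^{-5Nm_k}$, \eqref{graham} gives
\begin{equation}\label{ball}
\xi+\delta e_j+v\in\Omega_k\qquad\text{for }v\in\ker d\nu,\ |v|\leq c''\delta^{1/4}.
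\end{equation}

\emph{Step 4.} Apply Steps 1--3 with $2R$ in place of $R$. Near $Z_k$ the boundary is a graph $\re z_j=h(u)$ over a convex set in the remaining real variables $u$. The function $h$ is convex, with gradient bounded independently of $k$. Normalize the supporting functions by $\re d\nu(e_j)=1$. Let $\nu,\nu'$ be supporting functions at points $\xi,\xi'$ over $u,u'$, and let $p,p'$ be the corresponding subgradients of $h$. Evaluating $\re\nu'$ on the set \eqref{ball} gives
\[
\delta^{1/4}\operatorname{dist}([d\nu],[d\nu'])\lesssim\delta+\re\nu'(\xi)\leq\delta+\re\nu'(\xi)+\re\nu(\xi')=\delta+(p-p')\cdot(u-u').
\]
Divide a segment in the $u$-space into $\lceil\delta^{-1/2}\rceil$ equal parts, and add these inequalities for consecutive points. The last terms telescope, with sum $O(\delta^{1/2})$. So the directions at the endpoints differ by $O(\delta^{1/4})$. This proves (a).
\end{proof}

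Fix a standard sequence $(\Omega_k)$. For $y\in\RR^n$ with $|y|\leq3$, let $\xi(y)=\xi_k(y)$ minimize $\sum\re z_j$ on $\overline{\Omega}_k\cap\{\im z=y\}$. Then $\xi_k(y)\to iy$ uniformly. For $0<r\leq1$ put
\begin{gather*}
\Omega_k(y,r)=r^{-1}(\Omega_k-\xi(y)),\\
Z_j(y,r)=\{z\in\partial\Omega_k:\ |z-\xi(y)|\leq10r,\ \re(z-\xi(y))_l\geq r/4\ \text{ for }l\neq j\}.
\end{gather*}
Below, $o(1)$ refers to $k\to\infty$ and is uniform in $y$ and $r$.

\begin{lemma}\label{scales}
\textup{(a)} For all choices of $y_k$ and $r_k$, the sequence $\Omega_k(y_k,r_k)$ is standard. For large $k$,
\begin{equation}\label{ray}
\re g_j(\xi(y)+r\one)\leq Cs_jr^c,\qquad|g(\xi(y)+r\one)|\leq C|g(\one)| .
\end{equation}

\textup{(b)} There are directions $a_j=a_j(k)\to[dz_j]$ such that, for each $N$, the directions of the supporting functions at the points of $Z_j(y,r)$ are within $o(1)r^N$ of $a_j$.
\end{lemma}

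\begin{proof}
Fix a small $\varepsilon=\varepsilon(n)>0$. Call $r$ \emph{admissible} if, for all $y$ and all $r'\in[r,1]$,
\[
|g(\xi(y)+r'\one)|\leq|g(\one)|^{1/2},\qquad\Omega_k(y,r')\cap\{|z|\leq1\}\subset\{\re z_j>-\varepsilon\text{ for all }j\}.
\]
For large $k$ the value $r=1$ is admissible.

Let $r_k$ be admissible, and let $\Xi$ be a limit of $\Omega_k(y_k,r_k)$. For $v\in\HH^n$ and large $k$, the domain $\Omega_k$ contains $\xi(y_k)+v$, and hence $\xi(y_k)+r_kv$. So $\Xi\supset\HH^n$, and by convexity $\Xi=B+i\RR^n$ with $B\supset\RR^n_+$. By admissibility, $B$ contains no line and $\Xi$ is the domain of a blow-up. The inclusion $\Xi\supset\HH^n$ gives $d_\Xi(\one,\one+isv)=O(\log s)$. Lemma \ref{tube} now shows that $B$ is a simplicial cone. The function $\sum x_j$ is positive on its nonzero recession directions, and it attains its minimum on $\overline B$ at $0$. So the vertex is $0$. Thus $\Lambda\Xi=\HH^n$ for a real linear map $\Lambda$, which can be taken close to the identity because $\varepsilon$ is small.

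By Theorem \ref{KL}, the blow-up map is close to a product in the coordinates $\Lambda z$, up to a permutation. For large $k$ this permutation can be read off from $g$ on a Kobayashi ball of fixed large radius about $\xi(y)+r\one$. It is the same for comparable admissible scales, and it is trivial for $r=1$. So it is always trivial.

Consider the path $t\mapsto g_j(\xi(y)+e^{-t}\one)$, $0\leq t\leq\log(1/r_k)$, and prolong it to $t<0$ by the geodesic ray towards $\infty$. By the form of the blow-ups, it is a uniform quasi-geodesic on intervals whose length tends to infinity. Near $t=0$ this uses $\varphi_j(\infty)=\infty$. So it is a uniform quasi-geodesic issuing from $\infty$. This gives \eqref{ray} for admissible $r$, and it shows that the factors of the blow-ups fix $\infty$. Therefore $\Lambda\Omega_k(y_k,r_k)$ is standard, with depth at least $m_k+c\log(1/r_k)-C$.

Lemma \ref{flat}(a) applies along every such sequence. Hence, for each $N$ and all admissible $r$,
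\begin{equation}\label{osc}
\text{the supporting directions on $Z_j(y,r)$ form a set of diameter }o(1)r^N .
\end{equation}
The sets $Z_j(y,r)$ and $Z_j(y,r')$ meet if $r\leq r'\leq2r$. Summing \eqref{osc} over dyadic scales, we see that these directions are within $o(1)$ of $[dz_j]$. It follows that $B=\RR^n_+$. Together with \eqref{ray}, this shows that for large $k$ the scale $r/2$ is admissible whenever $r$ is. So all scales are admissible, and (a) is proved.

The origin is the only minimum point of $\sum x_j$ on $\overline{\RR^n_+}$. So (a) implies
\begin{equation}\label{lip}
\xi(y')-\xi(y)=i(y'-y)+o(1)|y'-y| .
\end{equation}
In particular, $Z_j(y,r)$ meets $Z_j(y',r)$ if $|y-y'|\leq r$. By \eqref{osc}, the directions on $Z_j(y,r)$ converge as $r\to0$ to a direction $a_j(y)$, with error $o(1)r^N$. Thus $a_j(y)$ and $a_j(y')$ differ by $O(|y-y'|^2)$. So $a_j$ is constant, which proves (b).
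\end{proof}

After linear changes of coordinates which tend to the identity, we may assume that $a_j=[dz_j]$. The projection of $\Omega_k\cap\{|z|<40\}$ to the $j$th coordinate is convex. Near the segment $i[-20,20]$ it is given by $\re z_j>h_j(\im z_j)$, where the convex function $h_j$ and its slope tend to $0$. Put
\[
\chi(\zeta)=\big(\zeta_j+h_j(\im\zeta_j)\big)_{j=1}^n .
\]
In the region considered, $\Omega_k\subset\chi(\HH^n)$. By Lemma \ref{scales}(b), the points of $Z_j(y,r)$ satisfy $0\leq\re z_j-h_j(\im z_j)\leq o(1)r^N$. Letting $r\to0$ gives $\xi(y)\in\chi(i\RR^n)$. By \eqref{lip} and a degree argument, every $\chi(iy)$ with $|y|\leq2$ is one of the points $\xi(\cdot)$. Moving inward from $Z_j$ in the direction $e_j$, we also obtain, for each $N$ and large $k$,
\begin{equation}\label{cusp}
\chi(\zeta)\in\Omega_k\quad\text{if }|\im\zeta|\leq2,\ \ \tfrac12r^N\leq\re\zeta_j\leq2r,\ \ \tfrac12r\leq\re\zeta_l\leq2r\ \ (l\neq j).
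\end{equation}

\begin{lemma}\label{psi}
For large $k$ there are uniform quasi-isometric embeddings $\psi_j:(U,d_\HH)\to\HH$ such that $g_j(\chi(\zeta))\approx\psi_j(\zeta_j)$ for all $\zeta\in U^n$ with $\re\zeta_1=\dots=\re\zeta_n$.
\end{lemma}

\begin{proof}
Fix $y_l\in(-1,1)$ for $l\neq j$. By Lemma \ref{scales}(a) and the local-to-global principle, $r+iy_j\mapsto g_j(\chi(iy+r\one))$ is a uniform quasi-isometric embedding of the geodesically convex set $U$. Let $\Psi_j(y)$ be its boundary value at $iy_j$. It suffices to show that $\Psi_j$ does not depend on the $y_l$.

Fix $N>1/c$. For $r^N\leq\delta\leq r$ put $p(y,\delta,r)=\chi(iy+\delta e_j+r\sum_{l\neq j}e_l)$. By \eqref{cusp}, $\Omega_k$ contains the polydisc about this point with radius $\delta/4$ in the $j$th variable and $r/4$ in the others. Lemma \ref{flat}(b), applied to the sequences of Lemma \ref{scales}(a), and \eqref{ray} give
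\[
\re g_j(p(y,\delta,r))\leq C\delta^c .
\]
The path $t\mapsto p(y,e^{-t}r^N,e^{-t}r)$, $t\geq0$, has bounded speed. It stays at finite distance from the ray $\chi(iy+e^{-t}r\one)$, so $g_j$ tends to $\Psi_j(y)$ along it. Summing over unit time intervals, we get
\[
|g_j(p(y,r^N,r))-\Psi_j(y)|\leq Cr^{cN}.
\]
If $y'_j=y_j$ and $|y'-y|=r$ is small, then $p(y,r^N,r)$ and $p(y',r^N,r)$ are at bounded distance. Hence $|\Psi_j(y)-\Psi_j(y')|\leq C|y-y'|^{cN}$. Since $cN>1$, the lemma follows.
\end{proof}

It remains to remove the restriction on the real parts. Let $W_k$ be the set of $\zeta\in\HH^n$ with $|\im\zeta|\leq1/2$ and $|\re\zeta|\leq1/k$.

\begin{proposition}\label{box}
For large $k$ we have $\chi(W_k)\subset\Omega_k$, and $g_j(\chi(\zeta))\approx\psi_j(\zeta_j)$ on $W_k$.
\end{proposition}

\begin{proof}
Let $C_0$ be a large uniform constant. Call $\zeta\in W_k$ \emph{good} if $\Omega_k$ contains the polydisc about $\chi(\zeta)$ with radii $\frac12\re\zeta_j$, and $d_\HH(g_j(\chi(\zeta)),\psi_j(\zeta_j))\leq C_0$ for all $j$. Put $\alpha(\zeta)=\max_{j,l}\log(\re\zeta_j/\re\zeta_l)$. For large $k$ the points with $\alpha=0$ are good.

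Suppose that bad points exist for infinitely many $k$. Choose a bad point $\zeta^k$ such that $\alpha_k=\alpha(\zeta^k)$ exceeds the infimum of $\alpha$ on the bad set by less than $1$. Put
\[
b_j^k=\Big(\min_l\re\zeta^k_l\big/\re\zeta_j^k\Big)^{1/\max(\alpha_k,1)}\in[e^{-1},1].
\]
A point $\zeta\in W_k$ with $\re\zeta_j=\tau b_j^k\re\zeta^k_j$ for all $j$, where $0<\tau\leq1$, has $\alpha(\zeta)=\max(\alpha_k-1,0)$. So it is good.

Translate $\chi(i\im\zeta^k)$ to $0$, divide the $j$th coordinate by $\re\zeta_j^k$, and pass to a limit $\Xi$. Then $\chi(\zeta^k)$ becomes $\one$, and we may assume $b^k\to b$. We have $b\in\Xi\subset\HH^n$ and $i\RR^n\subset\overline\Xi$. Hence $\Xi=B+i\RR^n$ with $B\subset\RR^n_+$ and $0\in\overline B$. By \eqref{ray}, sequences of good points are deep, so we obtain a blow-up $g^\infty:\Xi\to\HH^n$. The rescaled $\psi_j$ converge to uniform quasi-isometric embeddings $\psi_j^\infty:\HH\to\HH$. The maps $g^\infty$ and $\prod\psi_j^\infty$ are at bounded distance on
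\[
\{\tau b+iy:\ 0<\tau\leq1,\ y\in O\},
\]
where $O$ is a product of half-lines issuing from $0$.

Every vector in $\RR^n$ is a difference of two elements of $O$. It follows that $d_\Xi(b,b+isv)=O(\log s)$ for each $v$. By Lemma \ref{tube}, $B$ is a simplicial cone, and its vertex is the extreme point $0$. So $\Lambda\Xi=\HH^n$ for a real linear map $\Lambda$. After reordering the rows of $\Lambda$, we have $g_j^\infty(z)\approx\varphi_j((\Lambda z)_j)$ with uniform quasi-isometries $\varphi_j$. Letting $\tau\to0$ gives
\[
\varphi_j(i(\Lambda y)_j)=\psi_j^\infty(iy_j)\qquad(y\in O).
\]
Boundary values are injective, so $(\Lambda y)_j$ depends only on $y_j$. Thus $\Lambda$ is diagonal, $\Xi=\HH^n$, and we may take $\Lambda$ to be the identity. Now $\varphi_j$ and $\psi_j^\infty$ agree on a half-line issuing from $0$. Hence $\varphi_j(1)\approx\psi_j^\infty(1)$, with a constant which does not depend on $C_0$. If $C_0$ was chosen large enough, $\zeta^k$ is good for large $k$. This is a contradiction.
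\end{proof}

\section{Boundary extensions of quasi-isometries}

Let $f:P\to\Omega$ and $I$ be as in Theorem \ref{corner}.

\begin{defn}
A point $q=iy\in iI$ is \emph{tame} if there are independent complex linear functionals $L_j$, and quasi-isometric embeddings $\varphi_j$ of half-discs centered at $iy_j$ into $D_j=L_j(\Omega)$, such that
\begin{enumerate}
\item[(i)] $d_{D_j}(L_j(f(x)),\varphi_j(x_j))$ is bounded for $x$ near $q$;
\item[(ii)] $\Omega$ coincides with $\bigcap L_j^{-1}(D_j)$ near the point $\Phi(q):=\lim_{x\to q}f(x)$.
\end{enumerate}
The limit exists by (i). We write $\gamma_j(\eta)$ for the boundary value of $\varphi_j$ at $i\eta$, and $\Pi_j(q)$ for the complex hyperplane $\{L_j=\gamma_j(y_j)\}$.
\end{defn}

The tame points form an open set. They are also dense. Indeed, translate any point of $iI$ to $0$, and apply Lemma \ref{exist} and Proposition \ref{box} to a quasi-inverse $g$ of $f$. Near $\chi(0)$ the domain $\Omega_k$ equals the product $\chi(\HH^n)$. By convexity, the factors agree there with the projections of the whole of $\Omega_k$. Inverting the $\psi_j$, we see that $(\psi_j(0))_j$ is tame. By \eqref{ray} this point tends to $0$ as $k\to\infty$.

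In the next two lemmas, the second tame point $\tilde q$ may belong to another corner of $P$, described in other complex affine coordinates.

\begin{lemma}\label{hyper}
Let $q,\tilde q$ be tame. Suppose that $x_j$ is one of the coordinates at both points and that $x_j(q)=x_j(\tilde q)$. Then $\Pi_j(q)=\Pi_j(\tilde q)$.
\end{lemma}

\begin{proof}
Let $p,\tilde p$ be relative interior points of $\overline P\cap\{x_j=iy_j\}$, with $p$ near $q$, and let $o\in P$. By convexity, $p+t(o-p)$ and $\tilde p+t(o-\tilde p)$ stay at bounded distance as $t\to0$. Along the first segment $L_j\circ f$ tends to $\gamma_j(y_j)\in\partial D_j$, so it has the same limit along the second. Let $\tilde p$ tend to a tame point $q'$ near $\tilde q$ with $x_j(q')=iy_j$. We get $\Phi(q')\in\Pi_j(q)$. These points $\Phi(q')$ fill a product of $n-1$ arcs, whose complex affine span is $\Pi_j(\tilde q)$.
\end{proof}

\begin{lemma}\label{face}
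Let $q$ be tame and fix $j$. Let $F$ and $F'$ be the relative interiors of the planar convex sets
\[
\overline P\cap(q+\CC e_j)\quad\text{and}\quad\overline\Omega\cap\bigcap_{l\neq j}\Pi_l(q).
\]
There is a uniform quasi-isometry $\theta:F\to F'$ whose boundary value at each tame point $\tilde q\in\partial F$ is $\Phi(\tilde q)$.
\end{lemma}

\begin{proof}
For $l\neq j$, divide $x_l-iy_l$ by $t$, and divide $L_l-\gamma_l(y_l)$ by $|\varphi_l(iy_l+t)-\gamma_l(y_l)|$. Leave the $j$th coordinates unchanged, and let $t\to0$. The domains converge to $\HH^{n-1}\times F$ and $\prod_{l\neq j}T_l\times F'$, where $T_l$ is the tangent cone of $D_l$ at $\gamma_l(y_l)$. To see this for $\Omega$, note that any limit lies in the stated product. Its closure contains $\{0\}\times F'$, and by (ii) it contains $\prod T_l\times\{\zeta\}$ for some $\zeta$. Convexity gives the rest. The argument for $P$ is the same.

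By the Morse lemma, $\varphi_l(iy_l+t)$ approaches $\gamma_l(y_l)$ nontangentially. So by (i), the rescaled maps subconverge to a uniform quasi-isometry between the two products. By Theorem \ref{KL} and (i), one of its factors is a map $\theta:F\to F'$. For $\zeta\in F$, the points $f(\zeta+t\sum_{l\neq j}e_l)$ accumulate at a point of $F'$ at uniformly bounded distance from $\theta(\zeta)$. As $\zeta\to\tilde q$, these accumulation points tend to $\Phi(\tilde q)$, and hence so does $\theta(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corner}]
By Lemma \ref{hyper}, $\Pi_j$ depends only on $y_j$. We must show that these hyperplanes are parallel and extend to a continuous, locally injective family. As $I$ is connected, we may replace it by a relatively compact box $\prod I_j$. We treat $j=n$.

Fix a box of tame points, and let $J$ be its projection to the first $n-1$ variables. It provides coordinates $z'=(L_1,\dots,L_{n-1})$, which we complete by a coordinate $w$, and a map $\Gamma=(\gamma_1,\dots,\gamma_{n-1})$ on $J$. For $\eta$ in a dense open subset of $I_n$ there is a tame point over $J\times\{\eta\}$, and then
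\[
\Pi_n(\eta)=\{w=a(\eta)\cdot z'+b(\eta)\}
\]
with $a$ and $b$ continuous. For a residual set of $y'\in J$, the tame points are dense over $\{y'\}\times I_n$. For such $y'$, Lemma \ref{face} shows that
\begin{equation}\label{arc}
\eta\mapsto a(\eta)\cdot\Gamma(y')+b(\eta)
\end{equation}
extends to a continuous injective parametrization of a convex arc. Using $n$ values of $y'$ for which the points $\Gamma(y')$ are affinely independent, we see that $a$ and $b$ extend continuously to $I_n$. It remains to prove that $a$ is constant.

We claim that there is a ball $V\subset\CC^{n-1}$ such that, for a dense set of $\eta$, the part of $\Pi_n(\eta)$ over $V$ lies in $\overline\Omega$. By the Kuratowski--Ulam theorem, for a residual set of $\eta$ there are tame points $i(y',\eta)$, with $y'$ arbitrarily near the center of $J$, such that tame points are dense on all coordinate segments through them. Apply Lemma \ref{face} at such a point with $j<n$. The coordinate $L_j$ identifies $F'\subset\Pi_n(\eta)$ with a convex subdomain of $D_j$, and $\theta$ has the boundary values $\gamma_j$ on the $j$th side of $J$.

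Fix two disjoint closed intervals in this side. The domain $F$ contains a fixed one-sided neighborhood of the side, so the curves in $F$ which join the two intervals have modulus bounded below. Since $\theta$ is uniformly quasi-M\"obius on the boundary, the same holds for the curves in $F'$ which join the two image arcs. These arcs are fixed and disjoint, so the area of $F'$ is bounded below. Now $F'$ is convex, lies in $D_j$, and has a fixed arc of $\partial D_j$ in its boundary. Hence it contains a disc independent of $y'$ and $\eta$. The convex hull of these $n-1$ discs gives the claim.

Translate so that $V$ is centered at $0$. For each of these $\eta$ there is $\omega(\eta)$ of modulus one such that $\re\big(\omega\,(w-a\cdot z'-b)\big)>0$ on $\Omega$. Take two such values $\eta_1,\eta_2$, with increments $\Delta a,\Delta b$. Evaluate each of the two functions on the other hyperplane over $V$. This gives
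\[
c|\Delta a|\leq\re(\omega(\eta_1)\Delta b),\qquad c|\Delta a|\leq-\re(\omega(\eta_2)\Delta b),
\]
and so $2c|\Delta a|\leq|\Delta\omega|\,|\Delta b|$. The vector $\overline{\omega(\eta)}$ is an inner normal of the convex arc \eqref{arc}, so $\omega$ has bounded variation. Summing over fine partitions and using the continuity of $b$, we conclude that $a$ is constant.

Put $L_n=w-a\cdot z'$ and $\gamma_n=b$. The functionals obtained in this way are independent, as one sees at a tame point. The inclusions $\gamma_j(y_j)\in\partial L_j(\Omega)$ and $\Phi(iy)\in\partial\Omega$ pass from the tame points to all of $iI$ by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polydisc}]
A product of bounded planar convex domains is biholomorphic to the polydisc. Conversely, apply Theorem \ref{corner} with $P=\HH^n$ and $I=\RR^n$. By Lemma \ref{face} with $F=\HH$, the closure of $\gamma_j(\RR)$ is a closed curve, so it is all of $\partial D_j$. In the coordinates $L_j$ we thus have $\prod\partial D_j\subset\overline\Omega$ and $\Omega\subset\prod D_j$. Taking convex hulls gives $\Omega=\prod D_j$.
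\end{proof}

\section{Rigidity of convex domains}

Let $P$, $\Omega$ and $f$ be as in Theorem \ref{poly}. Write $\ell_j=u_j+iy_j$. For a face $E$ of $P$, let $E^\circ$ be its relative interior and $J(E)$ the set of facets containing it. Dimensions of faces are real, so $|J(E)|=2n-\dim E$.

If $\dim E=n$, then the $\ell_j$, $j\in J(E)$, are complex coordinates in which $P$ equals $\HH^n$ near $E^\circ$. Theorem \ref{corner} gives a boundary map $\Phi_E$ on $E^\circ$. If $\dim G=n-1$, then the relation in (G2) restricts to $\sum a_j\,dy_j=0$ on $G$. As $a_j/a_l\notin\RR$, this determines any two of the $dy_j$ from the others. Hence
\begin{equation}\label{indep}
\text{any $n-1$ of the $n+1$ forms $dy_j$, $j\in J(G)$, are independent on $G$.}
\end{equation}

\begin{lemma}\label{affine}
There are complex affine functions $L_1,\dots,L_m$, with $\re L_j\neq0$ on $\Omega$, such that $L_j\circ\Phi_E=\ell_j$ for each $n$-face $E$ and each $j\in J(E)$. The maps $\Phi_E$ are real affine, and they agree on common faces.
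\end{lemma}

\begin{proof}
Let $I_j$ be the interior of the range of $y_j$ on the $j$th facet. It is covered by the open intervals $y_j(G^\circ)$, where $G$ runs over the $(n-1)$-faces of this facet. Indeed, let $\eta\in I_j$, and take a vertex of the section of the facet by $\{y_j=\eta\}$. Either it is interior to an edge which crosses this level, or it is a vertex of the facet, with one edge going up and one going down. By (G1), two such edges span a $2$-face. In both cases $y_j-\eta$ changes sign on some $G$, since $n-1\geq2$.

We have $y_j(G^\circ)\subset y_j(E^\circ)$ if $G\subset E$. By Lemma \ref{hyper} and continuity, the hyperplanes $\Pi_j(\eta)$ given by different $n$-faces agree. So there are a single functional $L_j$ and a curve $\gamma_j:I_j\to\partial L_j(\Omega)$ such that $L_j\circ\Phi_E=\gamma_j(y_j)$ whenever $j\in J(E)$. In particular, $\Phi_E$ extends continuously to $G^\circ$ for each $(n-1)$-face $G\subset E$.

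Let $E,E'$ be two $n$-faces containing $G$, and let $p\in G^\circ$. Fixing the $n-1$ functions $\ell_j$, $j\in J(E)\cap J(E')$, defines a complex line through $p$. By (G2) it meets $\overline P$ in a polygon with a vertex at $p$, whose adjacent sides lie in $E$ and $E'$. For a dense set of $p$, the tame points are dense on both sides. Lemma \ref{face} and the continuity of the boundary values of $\theta$ then give $\Phi_E(p)=\Phi_{E'}(p)$. By continuity this holds on all of $G^\circ$.

Any $n$ of the $L_j$, $j\in J(G)$, belong to an $n$-face and so are independent. Hence their linear relation $\sum b_jL_j=0$ has all $b_j\neq0$, and
\begin{equation}\label{web}
\sum_{j\in J(G)}b_j\gamma_j(y_j)=0\quad\text{on }G^\circ .
\end{equation}
Fix $j$, and differentiate \eqref{web}, in the sense of distributions, along constant vectors on which $dy_j\neq0$. By \eqref{indep}, each derivative can be chosen to annihilate any $n-2$ of the other $n$ terms. Thus $\gamma_j''=0$ on $I_j$ if $n\geq4$, and $\gamma_j'''=0$ if $n=3$.

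Let $n=3$, and let $c_j$ be the quadratic coefficient of $\gamma_j$. The squares of three pairwise independent linear forms on a plane are independent. So by \eqref{web}, the four numbers $c_j$, $j\in J(G)$, are all zero or all nonzero. Suppose that some $c_j\neq0$, and take a $3$-face $E$ in that facet. For every $2$-face $G\subset E$ and every $l\in J(G)$, we can write $\gamma_l(\eta)=c_l(\eta-\eta_l)^2+\mathrm{const}$ with $c_l\neq0$ and $\eta_l\in\CC$. Differentiating \eqref{web} gives
\[
\sum_{l\in J(G)}b_lc_l(y_l-\eta_l)\,dy_l=0
\]
on the complexification of the plane of $G$. At the point where two of the factors $y_l-\eta_l$ vanish, the other two vanish as well, by \eqref{indep}. Taking real parts, we find that the plane of $G$ contains the point of the affine hull of $E$ with coordinates $y_l=\re\eta_l$, $l\in J(E)$. But the planes of the faces of a bounded $3$-dimensional polytope have no common point. So all $c_j$ vanish.

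Each $\gamma_j$ is therefore affine and nonconstant. Replace $L_j$ by a complex affine function of $L_j$, so that $\gamma_j(\eta)=i\eta$. The boundary of the convex domain $L_j(\Omega)$ then contains a segment of $i\RR$, so $\re L_j\neq0$ on $\Omega$. The $\Phi_E$ are affine and agree on common $(n-1)$-faces. By (G1) they agree on all common faces.
\end{proof}

\begin{proposition}\label{equiv}
There is an affine equivalence $A$ which extends all the $\Phi_E$, and $A(P)=\Omega$.
\end{proposition}

\begin{proof}
For a vertex $v$, let $A_v$ be the real affine map of $\CC^n$ which agrees with the $\Phi_E$ at $v$ and at its $2n$ neighbors. It agrees with them on every $2$-face through $v$. If $v'$ is a neighbor of $v$, then each neighbor of $v'$ lies in a $2$-face containing the edge $vv'$. Hence $A_v=A_{v'}$, and $A=A_v$ does not depend on $v$.

We have $L_j\circ A=\ell_j$ at the vertices of the $j$th facet, and so on $\{u_j=0\}$. Therefore
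\[
L_j\circ A=p_j\ell_j+q_j\overline{\ell_j},\qquad p_j-q_j=1 .
\]
Take any $n+1$ indices, and nontrivial relations $\sum a_j\,d\ell_j=0$ and $\sum b_j\,dL_j=0$ among them. Separating the linear and antilinear parts gives
\begin{equation}\label{kappa}
b_jp_j=\kappa a_j,\qquad b_jq_j=\kappa'\overline{a_j}
\end{equation}
for some $(\kappa,\kappa')\neq(0,0)$. In particular all $b_j\neq0$. So if one $q_j$ vanishes then all do, and the same holds for the $p_j$.

Suppose that none of them vanishes. Multiply each $d\ell_j$ by a unimodular number so that the new ratio $q_j/p_j$ is positive. Then \eqref{kappa} shows that, in every relation, $\overline{a_j}/a_j$ does not depend on $j$. So each new $d\ell_j$ is a real combination of the first $n$, contrary to (G3).

Hence $L_j\circ A=\ell_j$ for all $j$, or $L_j\circ A=-\overline{\ell_j}$ for all $j$. In either case $A$ is an affine equivalence. The vertices of $A(P)$ lie in $\overline\Omega$, so $A(P)\subset\Omega$. The hyperplanes $\{\re L_j=0\}$ which bound $A(P)$ do not meet $\Omega$, so $A(P)=\Omega$.
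\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
By Proposition \ref{equiv} we may assume that $\Omega=P$ and that each $\Phi_E$ is the identity. We must bound $\beta(x)=d_P(x,f(x))$. For an $n$-face $E$, consider the convex set
\[
P_E(\varepsilon)=\Big\{x\in P:\ \max_{j\in J(E)}u_j(x)<\varepsilon\min_{l\notin J(E)}u_l(x)\Big\}.
\]

\emph{Step 1. There is a uniform $C_0$ with the following property. For each $C_1$ there is $\varepsilon>0$ such that $x\in P_E(\varepsilon)$ and $\beta(x)\leq C_1$ imply $\beta(x)\leq C_0$.}

Let $x_k\in P_E(1/k)$ with $\beta(x_k)\leq C_1$. Rescale the coordinates $\ell_j$, $j\in J(E)$, by affine automorphisms of $\HH$ so that $x_k=\one$. Then $P$ equals $\HH^n$ on Euclidean balls whose radii tend to infinity, and $f$ subconverges to a quasi-isometry $f_\infty$ of $\HH^n$. By Theorem \ref{KL}, $f_\infty$ has a finite boundary value at $iy$ for a dense set of $y\in\RR^n$. For such $y$ choose rescaled tame points $iy_k\to iy$, and consider the image of the ray $iy_k+e^{-t}\one$.

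As long as this image stays in a fixed bounded set, the rescalings of $f$ along the ray subconverge to quasi-isometries of $\HH^n$. By Theorem \ref{KL} and the local-to-global principle, each component of the image is then a uniform quasi-geodesic. It follows the corresponding component for $f_\infty$ during a time which tends to infinity. By the Morse lemma, the image stays bounded for all $t$, and its endpoint tends to $f_\infty(iy)$. This endpoint is $iy_k$, so $f_\infty(iy)=iy$. Thus $f_\infty$ is uniformly close to the identity, which proves Step 1.

The function $\beta$ changes by at most a uniform constant $C$ between points at distance at most $1$. It is bounded near a tame point of $E$. Take $C_1$ larger than this bound and than $C_0+C$. Since $P_E(\varepsilon)$ is connected, Step 1 gives $\beta\leq C_0$ on $P_E(\varepsilon)$. We may use one $\varepsilon$ for all $E$.

\emph{Step 2. Every point of $P$ is within a bounded distance of $\bigcup_EP_E(\varepsilon)$.}

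Suppose that $|J|<n$ and that $u_j(x)\leq\varepsilon's$ for $j\in J$, where $s=\min_{l\notin J}u_l(x)$. By (G2) we can fix a vector $v$, depending only on $J$, such that $d\ell_j(v)=0$ for $j\in J$ and the numbers $d\ell_l(v)$, $l\notin J$, are pairwise independent over $\RR$. The polygon $\{\zeta:x+s\zeta v\in P\}$ has at most $m$ sides, and its boundary is at distance $\asymp1$ from $0$. So one side contains a segment of length $\asymp1$ at distance $\lesssim1$ from $0$. One function $u_l$, $l\notin J$, vanishes on this segment. The others are nonnegative on it and vary along it at a rate $\asymp s$, so they are $\gtrsim s$ at its midpoint.

Move towards the midpoint through a Kobayashi distance bounded in terms of $\varepsilon'$. We reach a point which satisfies our assumption with $J\cup\{l\}$ and $C\varepsilon'$ in place of $J$ and $\varepsilon'$. Start from $J=\emptyset$ with a small $\varepsilon'$, and repeat this $n$ times. The $n$ facets obtained meet in an $n$-face $E$, as one sees by replacing their $u_j$ by $0$ and keeping their $y_j$. The final point lies in $P_E(\varepsilon)$.

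Steps 1 and 2 show that $\beta$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For bounded convex domains $D,D'$, let $\Delta(D,D')$ be the infimum of the Hausdorff distance between $A(D)$ and $D'$ over all affine equivalences $A$. By compactness, it vanishes only if $D$ and $D'$ are affinely equivalent. For $N\geq1$, let $\mathcal F_N$ be the set of $D$ for which there are a convex domain $D'$, an $N$-quasi-isometry $f:D\to D'$ and a point $o\in D$ such that
\[
D'\subset\{|z|<N\},\quad \operatorname{dist}(o,\partial D)\geq\tfrac1N,\quad \operatorname{dist}(f(o),\partial D')\geq\tfrac1N,\quad\Delta(D,D')\geq\tfrac1N .
\]
Every domain for which the conclusion fails lies in some $\mathcal F_N$.

Suppose that $D_k\in\mathcal F_N$ converges to a polytope $P$ in general position. By Blaschke's selection theorem and Lemma \ref{frankel}, along a subsequence the domains $D'_k$ converge to a bounded convex domain $\Omega$, and the maps $f_k$ converge, up to bounded error, to a quasi-isometry $P\to\Omega$. Theorem \ref{poly} gives an affine equivalence with $A(P)=\Omega$. Then $\Delta(D_k,D_k')\to0$, a contradiction.

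So the closure of $\mathcal F_N$ contains no polytope in general position. These polytopes are dense, and hence each $\mathcal F_N$ is nowhere dense.
\end{proof}

\end{document}
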